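% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\NoBlackBoxes
\pagewidth{6.4truein}
\pageheight{9truein}
\def\real{{\Bbb R}}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\pa{\partial}
\topmatter
\title On hyperbolic symmetry without reflections
\endtitle
\abstract
A Gidas-Ni-Nirenberg theorem is proved for convex nonlinearities on the complex,
quaternionic and octonionic hyperbolic spaces, in every dimension. It implies that the
stationary nonlinear Schr\"odinger equation has exactly one positive finite-energy solution,
up to isometry, for every subcritical exponent. Moving planes are replaced by a
plurisubharmonic extension in one extra variable.
\endabstract
\endtopmatter

\document

The calculation of a sharp Sobolev constant usually rests on radial symmetry for an
Euler-Lagrange equation. Beckner \cite3 found the sharp constant for the Grushin operator
by passing to the hyperbolic plane, where the equation is
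$$-\Delta u-\Lambda u=u^p\ .\tag1$$
On real hyperbolic space symmetry comes from reflections. The other hyperbolic spaces,
whose boundaries have mixed homogeneity, contain no totally geodesic hypersurface, so
there is no plane to move. It is shown here that positive solutions are radial on these
spaces as well.

Let $M$ be hyperbolic space of dimension $n\ge2$ over $\Bbb C$, $\Bbb H$ or $\Bbb O$
($n=2$ for $\Bbb O$), with sectional curvatures filling $[-1,-\frac14]$. Let $m=1,3,7$
respectively, and set
$$d=(m+1)(n-1)\ ,\qquad N=\dim M=d+m+1\ ,\qquad \rho=\frac d2+m\ ,\qquad \mu=\frac{m-1}2\ .$$
The $L^2$ spectrum of $-\Delta$ begins at $\rho^2/4$.

\proclaim{Theorem 1}
Let $f\in C^1([0,\infty))$ be convex, with $f(0)=0$ and $f'(0)<(\rho^2-1)/4$. Every
positive solution $u\in L^2(M)\cap L^\infty(M)$ of
$$\Delta u+f(u)=0\tag2$$
is a strictly decreasing function of the distance from some point of $M$. If $f'(0)<0$,
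it suffices to assume that the solution tends to zero at infinity.
\endproclaim

\proclaim{Theorem 2}
For $1<p<(N+2)/(N-2)$ and $\Lambda<(\rho^2-1)/4$, equation {\rm(1)} has exactly one
positive solution in $H^1(M)$, up to isometries of $M$.
\endproclaim

Since $\rho\ge2$, every $\Lambda\le0$ is included. For $p=1+1/q$ and $\Lambda=q(\rho-q)$
with $q>(\rho+1)/2$, the solution is $[q(q-\mu)]^q\cosh^{-2q}(r/2)$. This is the analogue
of the extremal in Theorem~7 of \cite3.

On $\real^N$ the corresponding results are due to Gidas, Ni and Nirenberg \cite6 and
Kwong \cite9. For real hyperbolic space see Kumaresan and Prajapat \cite8, Almeida,
Damascelli and Ge \cite1, and Mancini and Sandeep \cite{10}. The symmetry proofs in these
papers use reflections. On $M$, the isoperimetric property of balls (see the recent
preprint of Kalaj \cite7) allows one to symmetrize a minimizer, but it gives no information
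about other positive solutions. Theorem~1 assumes neither minimality nor a bound on the
Morse index.

The proof extends $u$ to $\Omega=M\times(0,\infty)$ by means of the operator
$$L=e^{-\la}\Delta+(1-e^{-\la})(\pa_\la^2+\rho\,\pa_\la)\ .$$
To see where $L$ comes from, embed $M$ in a larger hyperbolic space with real codimension
$\delta$, and let $e^\la=\cosh^2(\frac12\operatorname{dist}(\cdot,M))$. On functions
invariant under normal rotations, the Laplacian is $L+\frac\delta2\pa_\la$. Thus $L$ is the
formal case $\delta=0$, and it retains symmetries that mix the old directions with the new
ones. A related extension of the Heisenberg sublaplacian is studied in \cite5, and a
plurisubharmonic extension is used for the CR Yamabe equation in \cite{12}.

The following geometric facts are standard (see \cite2, \cite4). A choice of point at
infinity gives coordinates $(x,t,y)\in\real^d\times\real^m\times\real_+$ on $M$. There are
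skew matrices $J_1,\dots,J_m$ with $J_aJ_b+J_bJ_a=-2\delta_{ab}$, and
$$\nabla_H=\nabla_x+\frac12\sum_aJ_ax\,\pa_{t_a}\ ,\qquad
\Delta_H=\nabla_H\cdot\nabla_H\ ,\qquad
\nabla_H\cdot J_a\nabla_H=-\frac d2\,\pa_{t_a}\ .\tag3$$
With $Y=y\pa_y$, the frame $(\sqrt y\,\nabla_H,\,y\nabla_t,\,Y)$ is orthonormal. It is
invariant under the transitive group of isometries generated by left translations in
$(x,t)$ and dilations. One has
$$\Delta=y\Delta_H+y^2\Delta_t+Y^2-\rho Y\ ,\qquad dV=y^{-\rho-1}\,dx\,dt\,dy\ .$$
A {\it line\/} will mean a complex, quaternionic or octonionic geodesic line, of real
dimension $m+1$. Each tangent space is the orthogonal sum of the tangent spaces to $n$
lines. The lines through infinity are the sets $x=\text{const}$, and their Laplacian is
$\Delta_\ell=y^2\Delta_t+Y^2-mY$.

For $o\in M$ let $r$ be the distance from $o$ and $\psi_o=\cosh^2(r/2)$. For a function
$\psi$ on $M$ write $S_\psi=2\nabla^2\psi-\psi\,\text{Id}$. Then
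$$|\nabla\psi_o|^2=\psi_o(\psi_o-1)\ ,\qquad S_{\psi_o}=(\psi_o-1)\Pi_o\ ,\qquad
S_{1/y}=y^{-1}\Pi_\infty\ ,\tag4$$
where $\Pi_o$ and $\Pi_\infty$ project onto the line through $o$ and the line through
infinity. In particular $\Delta\psi_o=(\rho+1)\psi_o-\frac{m+1}2$. For
$a=(a_0,a')\in\real\times\real^m$ set
$$\psi^a=y^{-1}\Big[\big(y+\tfrac14|x|^2-a_0\big)^2+|t-a'|^2\Big]\ .$$
If $a_0<0$, then $\psi^a=4|a_0|\psi_o$ with $o=(0,a',|a_0|)$.

Call a second-order operator $H$ on $\Omega$ {\it admissible\/} if
\roster
\item"(i)" its principal symbol is nonnegative and $H1=0$;
\item"(ii)" its coefficients, relative to covariant derivatives on $M$ and $\pa_\la$, are
smooth, independent of $\la$ and $O(\psi_o)$;
\item"(iii)" $(1-e^{-\la})H$ commutes with $L$.
\endroster
This class is invariant under the isometries of $M$. To describe the examples that are
needed, put $\eta=e^{-\la}y$ and $\theta=y-\eta$. Then $(x,t,\eta,\theta)$ are coordinates
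on $\Omega$, and $y\pa_\theta=Y+\pa_\la$. Define
$$\gather
A=\Delta_H-\frac d2\pa_\theta\ ,\qquad B=\Big(\pa_\theta-\sum_aJ_a\pa_{t_a}\Big)\nabla_H\ ,
\qquad C=\pa_\theta^2+\Delta_t\ ,\qquad D=y(\pa_\theta,\nabla_t)\ ,\\
H_\psi=\operatorname{tr}(S_\psi\nabla^2)-2\nabla\psi\cdot\nabla(\pa_\la+\mu)
+\psi\,\pa_\la^2+(\rho\psi-\Delta\psi)\pa_\la\ ,
\endgather$$
and note that
$$y^2C=\Delta_\ell+2Y(\pa_\la+\mu)+\pa_\la^2-\pa_\la\ .\tag5$$
Finally let $s=e^\la\psi_o$. A level set of $s$ in $\overline\Omega$ is a closed ball whose
boundary is a geodesic sphere about $o$ in $M\times\{0\}$.

\proclaim{Lemma}
For $\xi\in\real^d$, $o\in M$ and $a\in\real^{m+1}$, the operators
$$y\Big[A+(\xi-x)\cdot B+\tfrac14|\xi-x|^2C\Big]\ ,\qquad H_{\psi_o}\ ,\qquad
H_{\psi^a}\ ,\qquad H_{\psi_o-1}$$
are admissible. The last one differentiates only along the level sets of $s$, and it is
elliptic on each of them.
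\endproclaim

\proclaim{Theorem 3}
Let $u$ be as in Theorem~{\rm1}. There is a positive function
$U\in C(\overline\Omega)\cap C^2(\Omega)$ with
$$LU+f(U)=0\ ,\qquad U(\cdot,0)=u\ ,\tag6$$
such that for each admissible $H$, either $HU>0$ throughout $\Omega$ or $HU\equiv0$. For
some $\nu>(\rho+1)/2$,
$$U=O(s^{-\nu})\ ,\qquad |\nabla U|+|\pa_\la U|=O(e^{\la/2}s^{-\nu})\ ,\tag7$$
and the second derivatives of $U$ are $O(\psi_o^{-\nu})$ for $\la$ in compact subsets of
$(0,\infty)$.
\endproclaim

Theorem~3 provides two nonnegative determinants formed from second derivatives of $U$. The
symmetry of $u$ will follow because a Pohozaev identity forces their integrals to vanish.

\demo{Proof of Theorem 1}
A prime denotes $\pa_\la$. Set $W=U'+\mu U$. Since $\xi$ is arbitrary in the Lemma,
Theorem~3 gives
$$(AU)(CU)-|BU|^2\ge0\ .\tag8$$
Next let $b=(b_0,b')\in\real\times\real^m$ and take $\psi=\frac14\psi^a$ with
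$a=(-1-2b_0,2b')$. At the point $(x,t,y)=(0,0,1)$,
$$\gather
\psi=1+2b_0+|b|^2\ ,\qquad \nabla\psi=-(b_0+|b|^2)\pa_y-b'\cdot\nabla_t\ ,\\
S_\psi=|b|^2\Pi_\infty\ ,\qquad \rho\psi-\Delta\psi=\mu(1+2b_0)-|b|^2\ .
\endgather$$
The last two formulas follow from (4) when $a_0<0$, and then hold for all $a$ because both
sides are polynomials in $a$. By (5), $H_\psi U=W'+2b\cdot DW+|b|^2y^2CU$ at this point.
Translations and dilations now give
$$W'\,y^2CU-|DW|^2\ge0\tag9$$
throughout $\Omega$. The main step is to show that (9) is an equality.

Write $\langle G\rangle=\int_MG\,y^{-1}dV$, which is a function of $\la$. Integration by
parts gives
$$\langle YG\rangle=(\rho+1)\langle G\rangle\ ,\qquad
\langle y^i\pa_\theta G\rangle=(\pa_\la+\rho+2-i)\langle y^{i-1}G\rangle\ .\tag10$$
With $F(v)=\int_0^vf$, define
$$\gather
h=\langle y|\nabla_HU|^2\rangle\ ,\qquad k=\langle (YU)^2+y^2|\nabla_tU|^2\rangle\ ,\\
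j=\langle U'\,YU\rangle\ ,\qquad l=\langle U^{\prime\,2}\rangle\ ,\qquad
\Phi=\langle F(U)\rangle\ ,\qquad g=\langle|DU|^2\rangle=k+2j+l\ .
\endgather$$
Because $y^{-1}=O(e^r)$ and $2\nu>\rho+1$, the bounds in Theorem~3 show that any product of
two derivatives of $U$ of order at most two is integrable with this weight. The
integrations by parts below are therefore valid by approximation, with derivatives in $\la$
taken as distributions. The functions $h,k,j,l$ are $C^1$ on $(0,\infty)$, and by (7)
$$h,\ k,\ j,\ l=O(e^{-\rho\la})\ ,\qquad 0<\la<\infty\ .\tag11$$

With $E=e^\la-1$, equation (6) reads $\Delta U+E(U''+\rho U')+e^\la f(U)=0$. Multiply by
$YU$ and by $U'$, and use (10):
$$\gather
-\frac\rho2h-\frac{\rho-1}2k+E\Big(j'+\rho j-\frac{\rho+1}2\,l\Big)+(\rho+1)e^\la\Phi=0\ ,\\
-\frac12(h+k)'+j+E\Big(\frac12l'+\rho l\Big)+e^\la\Phi'=0\ .
\endgather$$
Apply $\pa_\la-1$ to the first equation and subtract $\rho+1$ times the second. The
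nonlinearity drops out, and
$$\frac12I_1+R+E\big[j''+\rho j'-(\rho+1)(l'+\rho l)\big]=0\ ,\tag12$$
where
$$I_1=h'+\rho h+\frac d2\,g\ ,\qquad R=(k+j)'+\mu k-(\rho-2\mu)j-(\rho-\mu)l\ .$$

The term $I_1$ is controlled by (8). For integrals in $(x,t)$ alone, the relations among
the $J_a$ and (3) give
$$\gather
\int\Delta_HU\,U_{\theta\theta}-|\nabla_HU_\theta|^2=-\frac12\pa_\theta^2\int|\nabla_HU|^2\ ,\\
\int\Delta_HU\,\Delta_tU=\int\Big|\sum_aJ_a\nabla_HU_{t_a}\Big|^2\ ,\qquad
2\int\nabla_HU_\theta\cdot\sum_aJ_a\nabla_HU_{t_a}=d\int U_\theta\,\Delta_tU\ .
\endgather$$
Hence
$$2\int(AU)(CU)-|BU|^2=-\pa_\theta^2\int|\nabla_HU|^2
-\frac d2\,\pa_\theta\int\big(U_\theta^2+|\nabla_tU|^2\big)\ ,$$
and by (10) and (8)
$$-(\pa_\la+\rho-1)I_1=2\big\langle y^3\big[(AU)(CU)-|BU|^2\big]\big\rangle\ge0\ .$$
So $e^{(\rho-1)\la}I_1$ is nonincreasing. By (11) the integral of $I_1$ over
$[\la,\la+1]$ is $O(e^{-\rho\la})$. It follows that $I_1\ge0$.

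The bracket in (12) is controlled by (9). Let $I_2=\langle W'y^2CU-|DW|^2\rangle\ge0$. For
$G=U'$ or $U''$,
$$\big\langle G\,(Y^2-Y+y^2\Delta_t)U\big\rangle
=\rho\langle G\,YU\rangle-\langle YG\,YU+y^2\nabla_tG\cdot\nabla_tU\rangle\ .$$
Together with (5) this gives
$$\align
\langle U'y^2CU\rangle&=\rho(j+l)+\frac12(l-k)'\ ,\\
\langle U''y^2CU-|DU'|^2\rangle&=\rho\Big(j'-\frac{\rho+1}2\,l\Big)-\frac12k''-\frac12l'\ .
\endalign$$
Now $I_2$ is the second expression plus $\mu$ times the first, minus $\mu g'+\mu^2g$. Thus
$$2I_2=-k''-3\mu k'-2\mu^2k+2(\rho-2\mu)(j'+\mu j)-(1+\mu)l'
+\big[2\mu(\rho-\mu)-\rho(\rho+1)\big]l\ ,$$
and therefore
$$2I_2+R'+2\mu R=j''+\rho j'-(\rho+1)(l'+\rho l)\ .$$
The right side is exactly the bracket in (12). Multiplication of (12) by $e^{(2\mu-1)\la}$
yields the basic identity
$$\frac{d}{d\la}\Big[(1-e^{-\la})e^{2\mu\la}R\Big]
=-e^{(2\mu-1)\la}\Big(\frac12I_1+2EI_2\Big)\le0\ .\tag13$$
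If $R$ were positive at some point, (13) would give $R\ge c/\la$ near $0$ with $c>0$. But
$\int_\ep^1R\,d\la$ stays bounded by (11). If $R$ were negative at some point, (13) would
give $R\le-ce^{-2\mu\la}$ for large $\la$. But the integral of $R$ over $[\la,\la+1]$ is
$O(e^{-\rho\la})$, and $\rho>2\mu$. Hence $R\equiv0$ and $I_2\equiv0$. So (9) is an
equality everywhere, and this is true for every choice of the point at infinity.

It remains to find the center. For any $o\in M$, one has $H_{\psi_o}U=W'$ on the ray
$\{o\}\times(0,\infty)$. On this ray $(e^{\mu\la}U')'=e^{\mu\la}W'$, while $U$ and
$e^{\mu\la}U'$ tend to zero by (7). Since $U>0$, the function $W'$ cannot vanish
identically there. By Theorem~3,
$$W'>0\quad\text{and}\quad U'<0\qquad\text{in }\Omega\ .\tag14$$
The $C^1$ function $W(\cdot,1)$ vanishes at infinity, so it has a critical point $o$. At
$(o,1)$ one has $|DW|=W'$, and equality in (9) says that $y^2CU=W'$. By (5) this means
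$\Delta_\ell U=\frac{m+1}2U'$. As the point at infinity varies, this relation is obtained
for every line through $o$. The sum over $n$ orthogonal lines is
$$H_{\psi_o-1}U=\Delta U-\frac N2U'=0\qquad\text{at }(o,1)\ .$$
By Theorem~3, $H_{\psi_o-1}U\equiv0$. Property (iii) and (6) then give
$H_{\psi_o-1}f(U)=0$ as well.

Fix a level set of $s$ and an interior point of it, and let $T$ be the affine function
tangent to $f$ at the value that $U$ takes there. On the level set $f(U)-T(U)$ is a
nonnegative solution of an elliptic equation with an interior zero, so it vanishes.
Consequently $f$ is affine on the range of $u$ over each geodesic sphere about $o$. For
strictly convex $f$ this already says that $u$ is radial.

In general, $f'$ is not constant on $(0,\max u)$, since otherwise $u$ would be an
eigenfunction below the spectrum. Being continuous and monotone, $f'$ takes uncountably
many values exactly once. So $u$ is constant on uncountably many spheres about $o$. If
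$\gamma$ is an isometry fixing $o$, then $u\circ\gamma-u$ solves a linear equation with
bounded potential and vanishes on the boundaries of arbitrarily thin annuli. It vanishes
in such an annulus by the maximum principle for narrow domains, and on $M$ by unique
continuation. Thus $u$ is radial. By the maximum principle $U$ is then constant on each
level set of $s$, and (14) shows that $u$ is strictly decreasing.
\enddemo

\demo{Proof of the Lemma}
In the coordinates $(x,t,\eta,\theta)$ let $Z=\eta\pa_\eta$. Then $Y=\theta\pa_\theta+Z$ and
$\pa_\la=\eta\pa_\theta-Z$, so that
$$L=\eta P+\eta^2\Delta_t+Z^2-\rho Z\ ,\qquad P=\Delta_H+\theta C\ .$$
Replace $(\theta,t)$ by $v=(v_0,\dots,v_m)=(\theta+\frac14|x|^2,t)$. Write
$\pa_\alpha=\pa/\pa v_\alpha$ and $J_0=\text{Id}$. In these variables
$\nabla_H=\nabla_x+\frac12\sum_{\alpha=0}^mJ_\alpha x\,\pa_\alpha$. Since
$J_\alpha x\cdot J_\beta x=\delta_{\alpha\beta}|x|^2$,
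$$\gather
P=\Delta_x+\sum_\alpha(J_\alpha x\cdot\nabla_x)\pa_\alpha+v_0\Delta_v+\frac d2\pa_0\ ,\\
A+(\xi-x)\cdot B+\frac14|\xi-x|^2C
=\sum_{i=1}^d\Big(\pa_{x_i}+\frac12\sum_\alpha(J_\alpha\xi)_i\,\pa_\alpha\Big)^2=:Q_\xi\ .
\endgather$$
Now $Q_0=\Delta_x$ commutes with the rotations $J_ax\cdot\nabla_x$, and
$[\Delta_x,x\cdot\nabla_x]=2\Delta_x$. Hence $Q_0P=(P+2\pa_\theta)Q_0$. Also
$P\theta=\theta(P+2\pa_\theta)$ as operators. Therefore $\theta Q_0=(1-e^{-\la})yQ_0$
commutes with $P$, and so with $L$. The coefficients of $yQ_0$ in the orthonormal frame are
$O(1+|x|^2/y)$, which is $O(\psi_o)$. So $yQ_0$ is admissible, and $yQ_\xi$ is a left
translate of it.

The map $\psi\mapsto H_\psi$ is linear and is compatible with isometries. By (4) and (5),
$$(1-e^{-\la})H_{1/y}=\theta C\ ,\qquad (1-e^{-\la})H_1=L-\Delta\ .$$
Both operators commute with $L$, the first because it is the coefficient of
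$\frac14|\xi|^2$ in $\theta Q_\xi$. The average of $1/y$ over the isometries fixing $o$ is a
radial solution of $\Delta\psi=(\rho+1)\psi$, hence a nonzero multiple of
$\psi_o-\frac{m+1}{2(\rho+1)}$. This proves (iii) for $H_{\psi_o}$ and $H_{\psi_o-1}$, and
(ii) is clear from (4). As $\psi^a$ is a polynomial in $a$, it is a finite linear
combination of functions $\psi^a$ with $a_0<0$. So (ii) and (iii) hold for every
$H_{\psi^a}$.

The symbol of $H_\psi$ at the covector $\zeta+\tau\,d\la$ is
$$\Sigma=S_\psi\zeta\cdot\zeta-2\tau\,\nabla\psi\cdot\zeta+\psi\tau^2\ .$$
For $\psi=\psi^a$ set $\sigma=\psi+4a_0$. The identities
$$S_\psi^2=\sigma S_\psi\ ,\qquad S_\psi\nabla\psi=\sigma\nabla\psi\ ,\qquad
|\nabla\psi|^2=\sigma\psi$$
hold for $a_0<0$ by (4), and hence for all $a$. They give
$\sigma\Sigma=|S_\psi\zeta-\tau\nabla\psi|^2$. Since $\sigma>0$ except at no more than one
point, $\Sigma\ge0$. This covers $H_{\psi_o}$ too.

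For $\psi=\psi_o-1$ one has $S_\psi=\text{Id}+(\psi_o-1)\Pi_o$. Splitting $\zeta$ into
radial and spherical parts gives
$$\Sigma=\Big(\zeta_r\cosh\frac r2-\tau\sinh\frac r2\Big)^2
+S_\psi\zeta^\perp\cdot\zeta^\perp\ ,$$
which vanishes exactly on the multiples of $ds$. Moreover, by (4),
$$H_{\psi_o-1}\,s=s\Big[(m+1)\Big(\psi_o-\frac12\Big)+\frac d2-(m+1)(\psi_o-1)-\frac N2\Big]=0\ .$$
So $H_{\psi_o-1}$ commutes with multiplication by $s$, and the last assertion follows.
\enddemo

\demo{Proof of Theorem 3}
Elliptic estimates show that $u\to0$ at infinity. Choose $\nu>(\rho+1)/2$ with
$\nu(\rho-\nu)>f'(0)$. Outside a ball $u$ is a subsolution for $\Delta+\nu(\rho-\nu)$, and
$e^{-\nu r}$ is a supersolution because $\Delta r\ge\rho$. For large $c$, the function
$(u-ce^{-\nu r})_+$ is an $L^2$ subsolution on $M$. It vanishes because
$\nu(\rho-\nu)<\rho^2/4$. When $f'(0)<0$, take $\nu=\rho$ and use the ordinary maximum
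principle, which needs only $u\to0$. In either case $u$ and $\nabla u$ are
$O(\psi_o^{-\nu})$.

Fix $\kappa>\max(2\rho+4,-f'(0))$. Then $\tilde f(v)=f(v)+\kappa v$ is convex and
increasing. One calculates
$$L\,\varphi(s)=s(s-1)\varphi''+\Big[(\rho+1)s-\frac{m+1}2\Big]\varphi'\ .$$
So the proper function $s^2$ is a supersolution for $\kappa-L$, and the minimum principle
for $\kappa-L$ holds on $\overline\Omega$ for continuous functions that are $O(s)$. The
function $\beta=(1-e^{-\la})^{1/2}$ satisfies
$$L\beta=\frac{\rho-1}2e^{-\la}\beta-\frac{e^{-2\la}}{4\beta}\ ,$$
so $(\kappa-L)\beta$ has a positive lower bound. Exhaust $\Omega$ by bounded domains and
use $u\pm c\beta$ as barriers. For each bounded continuous $G$ on $\overline\Omega$, this
gives a unique bounded continuous solution of
$$(\kappa-L)V=G\ ,\qquad V(\cdot,0)=u\ ,\tag15$$
and $V-u=O(\beta)$.

Let $\Cal P$ be the set of bounded continuous functions $G$ on $\overline\Omega$ such that
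$HG\ge0$ in distributions for every admissible $H$. The essential point is the following
claim: {\it if $G\in\Cal P$ and $G(\cdot,0)\le(\kappa-\Delta)u$, then $V\in\Cal P$.}

To prove it, average $V$, $G$ and $u$ over the isometry group against a smooth, nonnegative,
compactly supported approximate identity. Equation (15) and the hypotheses are preserved,
and it suffices to treat the averages. Powers of $\Delta$ can be moved onto the averaging
kernel as powers of the Casimir operator. So all derivatives of $V$ and $G$ along $M$ are
now bounded and continuous on $\overline\Omega$. The equation
$$(1-e^{-\la})(V''+\rho V')=\kappa V-e^{-\la}\Delta V-G$$
shows that $V'$ and $\nabla V'$ are bounded for $\la\ge1$ and are $O(|\log\la|)$ as
$\la\to0$. Let $H$ be admissible, let $\chi\ge0$ be its coefficient of $\pa_\la^2$, and put
$K=(1-e^{-\la})H$. Then $KV$ is continuous on $\overline\Omega$, it is $O(s)$, and
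$$(\kappa-L)KV=KG\ge0\ ,\qquad KV(\cdot,0)=\chi\big[(\kappa-\Delta)u-G(\cdot,0)\big]\ge0\ .$$
The minimum principle gives $KV\ge0$, which proves the claim.

Now let $U_0=0$, and let $U_{i+1}$ solve (15) with $G=\tilde f(U_i)$. The sequence is
increasing, and each term is $C^2$ in $\Omega$. Property (i) and the chain rule, applied to
smooth approximations of $\tilde f$, show that $\tilde f(U_i)\in\Cal P$ whenever
$U_i\in\Cal P$. On the boundary $\tilde f(U_i)\le\tilde f(u)=(\kappa-\Delta)u$. By the claim,
every $U_i$ lies in $\Cal P$. In particular $H_{\psi_o-1}U_i\ge0$, and the maximum principle
on the level sets of $s$ gives
$$U_i\le\max_{\{\psi_o=s\}}u=O(s^{-\nu})$$
uniformly in $i$. So $U_i$ increases to a solution $U\in\Cal P$ of (6). For admissible $H$,
$$KU\ge0\ ,\qquad(\kappa-L)KU=K\tilde f(U)\ge0\ .$$
The strong maximum principle gives the stated alternative for $HU$, and also $U>0$.

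For the derivative bounds let $w=\psi_o^{-\nu}$, so that $\Delta w=O(w)$. Then
$$L(U-u)=e^{-\la}f(u)-f(U)=O(|U-u|+\la w)\ .$$
On a thin slab $0<\la<\la_0$,
$$L(\sqrt\la\,w)\le-w\ ,\qquad L\big[(\la-\la^{3/2})w\big]\le-\tfrac12\sqrt\la\,w\ .$$
The first barrier gives $U-u=O(\sqrt\la\,w)$, and the second then gives $U-u=O(\la w)$. The
operator $L$ becomes uniformly elliptic after rescaling boxes of size $\sqrt\la\times\la$
for $\la\le1$, and boxes of size $e^{-\la/2}\times1$ for $\la\ge1$. Interior gradient
estimates, applied to $U-u$ and to $U$ respectively, yield (7). Schauder estimates give the
bound for second derivatives.
\enddemo

The argument has two limitations. Convexity of $f$ is needed to preserve the class
$\Cal P$. The weight $1/y$, which makes the derivatives in $y$ and $t$ enter (12) on the
same footing, requires decay faster than $e^{-(\rho+1)r/2}$. Nonconvex $f$ and the interval
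$(\rho^2-1)/4\le f'(0)\le\rho^2/4$ are therefore not treated here. On the hyperbolic plane,
where $\rho=1$, this threshold is the endpoint of the parameter range in Theorem~7 of
\cite3.

\head Appendix\endhead

Theorem~1 reduces Theorem~2 to an ordinary differential equation. This is handled by the
generalized Pohozaev method of Shioji and Watanabe \cite{11}. The point to check is a sign
condition on the volume density of $M$.

\demo{Proof of Theorem 2}
Radial functions in $H^1(M)$ embed compactly in $L^{p+1}(M)$, and $\Lambda<\rho^2/4$. So
minimization of the Sobolev quotient over radial functions gives a positive solution. Every
positive $H^1$ solution is bounded, by Moser iteration. It is therefore radial by Theorem~1,
and it is $O(e^{-\nu r})$ together with its gradient, where $2\nu>\rho+1$.

Let $\tau=r/2$, $\alpha=d+m$ and $\omega=\sinh^\alpha\tau\cosh^m\tau$. A prime now denotes
$d/d\tau$. The radial equation is
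$$u''+Pu'+4\Lambda u+4u^p=0\ ,\qquad P=\omega'/\omega=\alpha\coth\tau+m\tanh\tau\ .$$
Set $\ep=(p-1)/(p+3)$. Subcriticality means $\ep\alpha<1$, and hence $\ep\rho<1$. With
$a=\omega^{1+\ep}$ and $b=\frac{1-\ep}2Pa$, define
$$J(u)=\frac12au^{\prime\,2}+buu'+\frac12(bP-b'+4\Lambda a)u^2+\frac{4a}{p+1}u^{p+1}\ .$$
Then $J(u)$ tends to zero at $\tau=0$ because $\alpha\ge3$, and at infinity because
$2\nu>(1+\ep)\rho$. Differentiation gives $J(u)'=\frac{1-\ep}4\,aPGu^2$, where
$$G=\frac{16\ep\Lambda}{1-\ep}-\ep(1+\ep)P^2-(1+3\ep)P'-\frac{P''}P\ .$$
In terms of $v=\coth^2\tau\in(1,\infty)$ and $\phi(x)=[(1+\ep)x-2](1-\ep x)$,
$$G=\phi(\alpha)v+\frac{\phi(m)}v+\frac{2(\alpha^2-m^2)}{\alpha(\alpha v+m)}+\text{const}\ ,
\qquad G\big|_{v=1}=\frac{4\ep}{1-\ep}\big(4\Lambda-\rho^2+\ep^2\rho^2\big)<0\ .$$
The cubic $\pi(v)=v(\alpha v+m)G$ has leading coefficient $\alpha\phi(\alpha)>0$, and
$\pi(1)<0$. So it has one or three roots in $(1,\infty)$. For $m=3$ or $7$, one has
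$\pi(0)=m\phi(m)>0$, which leaves only one. For $m=1$, three such roots would force
$$\frac{2(\alpha^2-1)}{\alpha^2(1-\ep)^2}=\frac{\pi(-1/\alpha)}{\pi(0)}
<\Big(1+\frac1\alpha\Big)^3\ .$$
As $\alpha$ is odd, this requires $\alpha=3$ and $\ep<\frac14$. But then the product of the
roots is $(1-\ep)^2/[3(1-9\ep^2)]<1$, a contradiction. Thus $J(u)$ first increases and then
decreases, so $J(u)>0$ on $(0,\infty)$.

Suppose that $u$ and $\tilde u$ are two radial solutions with $u(0)<\tilde u(0)$. Put
$w=\tilde u/u$ and $X=w^2J(u)-J(\tilde u)$. Then
$$X(0)=0\ ,\qquad X'=2ww'J(u)\ ,\qquad(\omega u^2w')'=4\omega u^{p+1}(w-w^p)\ .$$
The last equation shows that $w'<0$ for as long as $w\ge1$. At a first positive zero of
$w'$ one would have $w<1$, and hence $X=\frac{4a}{p+1}u^{p+1}(w^2-w^{p+1})>0$. This is
impossible, since $X$ has been decreasing from zero. So $w'<0$ on $(0,\infty)$, and $X$ is
negative and decreasing. But $w$ is then bounded, so $X\to0$ at infinity. This
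contradiction completes the proof.
\enddemo

\Refs

\ref\no 1
\by L. Almeida, L. Damascelli and Y. Ge
\paper A few symmetry results for nonlinear elliptic PDE on noncompact manifolds
\jour Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \vol 19 \yr 2002 \pages 313--342
\endref

\ref\no 2
\by J.-P. Anker, E. Damek and C. Yacoub
\paper Spherical analysis on harmonic $AN$ groups
\jour Ann. Scuola Norm. Sup. Pisa \vol 23 \yr 1996 \pages 643--679
\endref

\ref\no 3
\by W. Beckner
\paper On the Grushin operator and hyperbolic symmetry
\jour Proc. Amer. Math. Soc. \vol 129 \yr 2001 \pages 1233--1246
\endref

\ref\no 4
\by J. Berndt, F. Tricerri and L. Vanhecke
\book Generalized Heisenberg groups and Damek-Ricci harmonic spaces
\publ Springer \yr 1995
\endref

\ref\no 5
\by R.L. Frank, M.d.M. Gonz\'alez, D.D. Monticelli and J. Tan
\paper An extension problem for the CR fractional Laplacian
\jour Adv. Math. \vol 270 \yr 2015 \pages 97--137
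\endref

\ref\no 6
\by B. Gidas, W.-M. Ni and L. Nirenberg
\paper Symmetry of positive solutions of nonlinear elliptic equations in $\real^n$
\inbook Mathematical Analysis and Applications, Part A
\publ Academic Press \yr 1981 \pages 369--402
\endref

\ref\no 7
\by D. Kalaj
\paper The Gromov-Ros conjecture for rank-one symmetric spaces of noncompact type
\paperinfo arXiv:2607.20055 \yr 2026
\endref

\ref\no 8
\by S. Kumaresan and J. Prajapat
\paper Analogue of Gidas-Ni-Nirenberg result in hyperbolic space and sphere
\jour Rend. Istit. Mat. Univ. Trieste \vol 30 \yr 1998 \pages 107--112
\endref

\ref\no 9
\by M.K. Kwong
\paper Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\real^n$
\jour Arch. Rational Mech. Anal. \vol 105 \yr 1989 \pages 243--266
\endref

\ref\no 10
\by G. Mancini and K. Sandeep
\paper On a semilinear elliptic equation in $\Bbb H^n$
\jour Ann. Scuola Norm. Sup. Pisa \vol 7 \yr 2008 \pages 635--671
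\endref

\ref\no 11
\by N. Shioji and K. Watanabe
\paper A generalized Poho\v zaev identity and uniqueness of positive radial solutions of
$\Delta u+g(r)u+h(r)u^p=0$
\jour J. Differential Equations \vol 255 \yr 2013 \pages 4448--4475
\endref

\ref\no 12
\paper Global classification and asymptotics for the CR Yamabe equation with an isolated
singularity
\paperinfo arXiv:2612.26787 \yr 2026
\endref

\endRefs
\enddocument
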